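\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,bm,enumitem}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\dd}{\mathrm d}
\newcommand{\TV}{\operatorname{TV}}
\newcommand{\Law}{\operatorname{Law}}
\newcommand{\Wa}{\mathcal W_1}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\cC}{\mathcal C}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\eps}{\varepsilon}

\title{Sharp dimension exponents for sampling from diffusions\\ with Lipschitz drift}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
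We determine how many drift evaluations are needed to draw one sample from a
diffusion $\dd X=b(X)\,\dd t+\sqrt2\,\dd B$ in $\R^d$ when $b$ is Lipschitz but
need not be a gradient. If $b$ is contractive with bounded condition number,
sampling the invariant law to total variation error $\eps$ takes
$\widetilde\Theta(d^{1/4}\eps^{-1/2})$ evaluations, for $\eps$ between
$d^{-1/6}$ and a small constant. Sampling the state at a fixed time takes
$\widetilde\Theta(d^{1/3})$ evaluations at constant accuracy. The lower bounds
hold for all adaptive randomized algorithms. Hence the subpolynomial complexity
recently proved for log-concave sampling does not survive the loss of gradient
structure. The upper bounds use cancellation at stationarity, which we extend to
non-reversible dynamics by proving a dimension-free sector condition.
\end{abstract}

\tableofcontents

\section{Introduction}

We consider the diffusion
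\begin{equation}\label{eq:sde}
 \dd X_t=b(X_t)\,\dd t+\sqrt2\,\dd B_t\,,\qquad |b(x)-b(y)|\le\beta\,|x-y|\,,
\end{equation}
in $\R^d$, with no further regularity of $b$. An algorithm is given a point
$x_0$ with $|b(x_0)|\le\sqrt{\beta d}$. It may use randomness and may evaluate
$b$ at adaptively chosen points. We count the evaluations it needs, in the worst
case, to output a sample within total variation distance $\eps$ of one of two
targets. The \emph{finite-time} target is the law of $X_{1/\beta}$ when
$X_0=x_0$. The \emph{equilibrium} target is the invariant law $\pi$, under the
contractivity condition
\begin{equation}\label{eq:contr}
 \ip{b(x)-b(y)}{x-y}\le-\alpha\,|x-y|^2\,,\qquad \kappa:=\beta/\alpha\,.
\end{equation}

When $b=-\nabla V$, the equilibrium problem is strongly log-concave sampling.
Its dimension exponent fell during 2026 to $1/6$ \cite{CCLZ26b} and then to
zero \cite{Ope26,GYH26}. Those algorithms are built on the density $e^{-V}$ and
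its Gaussian convolutions. For a general drift, as in a non-equilibrium steady
state, a min-max problem or a learned vector field, there is no formula for the
target density and only the dynamics is available.

For such drifts, the best dimension dependence we know of is $d^{1/2}$. It comes
from the strong order one of randomized midpoint rules \cite{KW19,HBE20}. The
classical lower bounds \cite{CC80,CLW21} concern the approximation of a
prescribed path, and Chen, Chewi, Lu and Zhang \cite{CCLZ26a} showed that
approximation in law can be cheaper. This leaves a basic question. Does
sampling from a diffusion have a polynomial cost in the dimension, and if so,
with what exponent? We answer it for both targets.

\subsection{Our results and their implications}

\noindent\textbf{Key takeaways.}
\begin{enumerate}[label=(\roman*),leftmargin=*]
\item \textbf{Non-reversible sampling is polynomially hard.} Every algorithm
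needs $\Omega(d^{1/4})$ evaluations at equilibrium, already for $\kappa=2$.
Gradient drifts need only $d^{o(1)}$.
\item \textbf{One integrator is optimal for both targets.} Two nested
quadratures on a common Brownian path attain both exponents.
\item \textbf{Equilibrium is easier than finite time.} The exponents are $1/4$
and $1/3$. The gap is exactly the gain from cancellation at stationarity.
\end{enumerate}

\begin{table}[ht]
\centering\small
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{@{}llll@{}}
\hline
Target and drift & Earlier upper bound & Earlier lower bound & This paper\\
\hline
Equilibrium, gradient & $d^{o(1)}$ \cite{Ope26,GYH26}
  & superpolylogarithmic \cite{ZS26} & ---\\
Equilibrium, general & $\widetilde O(d^{1/2})$
  & as above & $\bm{\widetilde\Theta(d^{1/4})}$\\
Finite time, general & $\widetilde O(d^{1/2})$
  & --- & $\bm{\widetilde\Theta(d^{1/3})}$\\
\hline
\end{tabular}
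\caption{Oracle calls at small constant accuracy and bounded $\kappa$. The
$d^{1/2}$ entries are what the mean-square analysis of randomized midpoint rules
gives in Wasserstein distance. Our upper bounds hold in both total variation and
$1$-Wasserstein distance.}
\end{table}

The precise statements are Theorems~\ref{thm:eq-up}, \ref{thm:fin-up},
\ref{thm:eq-low} and~\ref{thm:fin-low}.

\begin{theorem}[Equilibrium, informal]
Under \eqref{eq:sde} and \eqref{eq:contr},
$\widetilde O(\kappa^6d^{1/4}\eps^{-1/2})$ evaluations suffice to sample from
$\pi$. For $\kappa\ge2$ and $\eps$ below a universal constant,
$\Omega(\min\{d^{1/4}\eps^{-1/2},d^{1/3}\})$ evaluations are necessary.
\end{theorem}

\begin{theorem}[Finite time, informal]
Under \eqref{eq:sde},
$\widetilde O(d^{1/3}\eps^{-1/3}+d^{1/4}\eps^{-1/2})$ evaluations suffice to
sample $X_{1/\beta}$. Even for $\eps=1/2$, $\Omega(d^{1/3})$ evaluations are
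necessary.
\end{theorem}

\paragraph{Upper bounds.}
The organizing idea is from \cite{CCLZ26a}. One splits the local error into a
conditional mean and a centered fluctuation. The mean is evaluated under the
exact law, where it cancels. The fluctuation is controlled by a Stein kernel and
matters only at second order. In that paper, $\pi$ is explicit and the
time-reversed dynamics is again a Langevin dynamics. We have neither property.
In their place we prove that the semigroup of any contractive Lipschitz drift is
analytic on $L^2(\pi)$ with dimension-free constants, and that analyticity
persists after conditioning on the Brownian increment of the step. We also let
each fluctuation be smoothed by all later steps instead of by one. This turns a
global error $h^{3/2}\sqrt d$ into $h^2\sqrt d$.

\paragraph{Lower bounds and sharpness.}
At equilibrium we hide a small signal behind fast oscillations. The diffusion
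averages the oscillations out. An algorithm with few queries cannot, so its
output has excess variance in a subspace that it does not know. At finite time
we use the radius of a Brownian motion as a clock, which embeds a
one-dimensional integration problem.

Some parameters are not settled. We do not optimize the power of $\kappa$. At
equilibrium the bounds match for $\eps\ge d^{-1/6}$. At finite time they match
in $d$, but we do not determine the dependence on $\eps$.

\subsection{Related work}

\paragraph{Cancellation and smoothing.}
Pedrotti and Whalley \cite{PeW26} used cancellation at stationarity to sharpen
the bias of the Langevin Euler scheme. Second-order bounds for centered
perturbations appear in \cite{KN24,PaW26,CCLZ26b}, and our
Lemma~\ref{lem:stein} is a simple relative of them. The paper \cite{CCLZ26a}
combines the two ideas and obtains $d^{1/3}$ for an overdamped scheme and
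$d^{1/4}$ for an underdamped one, both for gradient drifts. Underdamped methods
\cite{SL19,CCRZ26} do not apply to our problem, since adding momentum to a
non-gradient force changes the invariant law. Picard iteration with high-order
quadrature is used in \cite{CCLZ26b}, and our telescoping argument is the
classical one of \cite{TT90}.

\paragraph{Sector conditions.}
Sector conditions are a standard hypothesis in the fluctuation theory of Markov
processes \cite{KLO12}. For linear drifts the sector is known exactly
\cite{CFMP05}. We are not aware of an earlier dimension-free bound for general
contractive drifts.

\paragraph{Query lower bounds.}
Lower bounds for log-concave sampling appear in \cite{CDLLN23,ZS26}. Xun and
Price \cite{XP26} prove a $\widetilde\Omega(\sqrt d)$ bound for diffusion
models, where the oracle is inexact and its Lipschitz constant grows with $d$.
Our oracle is exact and has a bounded Lipschitz constant. Our radial test is
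modeled on the one used against specific randomized schemes in \cite{CCLZ26a}. A
similar mismatch of covariances limits sample amplification \cite{AGSV20}. The
finite-time bound adapts Bakhvalov's argument for integration \cite{Bak59}.

\paragraph{AI usage.}
This paper, including its proofs, was written by an AI model.

\section{Preliminaries}

\subsection{Notation and normalization}

We write $|\cdot|$ for the Euclidean norm, $\norm\cdot_\HS$ for the
Hilbert--Schmidt norm and $\Wa$ for the $1$-Wasserstein distance. The constants
$c,C>0$ are universal and may change from line to line. The notations
$\widetilde O$ and $\widetilde\Theta$ hide powers of $\log(\kappa d/\eps)$.

Rescaling space by $\sqrt\beta$ and time by $\beta$, we take $\beta=1$ and
$\alpha=1/\kappa$. Put $W:=\sqrt2\,B$, and let $X^x$ be the solution started at
$x$. Its generator is $L=\Delta+b\cdot\nabla$ and its semigroup is $P_t$. With
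$m(x):=|b(x)|+\sqrt d$, Gr\"onwall's inequality gives, for $s,s'\le1$,
\begin{equation}\label{eq:disp}
 \norm{b(X^x_s)}_{L^2}\le Cm(x)\,,\qquad
 \norm{X_s^x-X_{s'}^x}_{L^2}\le\sqrt{2d\,|s-s'|}+C\,|s-s'|\,m(x)\,.
\end{equation}

Call a vector field \emph{regular} if it is smooth and all its derivatives of
order at least one are bounded. Let $\cC$ be the space of bounded smooth
functions with all derivatives bounded. It is preserved by the semigroup of a
regular drift. In the upper bounds we assume that $b$ is regular and
$|b(x_0)|\le2\sqrt d$. This loses nothing. Convolution with a narrow Gaussian
preserves \eqref{eq:sde} and \eqref{eq:contr} and changes $b$ uniformly little.
As the width tends to zero, the output law and the target converge weakly, and
$\TV$ and $\Wa$ are lower semicontinuous.

\subsection{The algorithm}

The parameters are an integer $N\ge4$ and a number $K\ge1$. Put $h:=2/N$ and
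$\eta:=c_0/(K^2\log(1/h))$, where $c_0$ is a small universal constant.

\paragraph{Quadrature.}
We use the trapezoidal rule after the substitution
$\vartheta(u):=1/(1+e^{-u})$. For a shift $U\in[0,1]$ and $i\in\mathbb Z$, let
\[
 \vartheta_i:=\vartheta(\eta(i+U))\,,\qquad
 w_i:=\eta\,\vartheta_i(1-\vartheta_i)\,,\qquad
 \theta_i:=\min\{\max\{\vartheta_i,h\},1-h\}\,,
\]
and define
\[
 Q_t^U[g]:=t\sum_iw_i\,g(t\theta_i)\,,\qquad
 \widetilde Q_t^U[g]:=t\sum_iw_i\,g(t\vartheta_i)\,.
\]
The algorithm uses $Q$, which has $O(K^2\log^2(1/h))$ distinct nodes. The rule
$\widetilde Q$ appears only in the analysis. Since $\vartheta'=\vartheta(1-\vartheta)$
has integral $1$ and total variation $1/2$, and $\vartheta'(u)\le e^{-|u|}$,
\begin{equation}\label{eq:rule}
 \frac12\le\sum_iw_i\le2\,,\qquad
 \sum_{i:\,\theta_i\ne\vartheta_i}w_i\le Ch\,,\qquad
 \E_{U\sim\mathrm{Unif}[0,1]}\,\widetilde Q^U_t[g]=\int_0^tg\,.
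\end{equation}

\paragraph{One step.}
A step of length $t\le h$ from $x$ draws independent uniform shifts $U,U'$ and a
Brownian path, and sets
\begin{equation}\label{eq:step}
 J_s:=Q_s^{U'}\bigl[r\mapsto b(x+W_r)\bigr]\,,\quad
 H_t:=Q_t^U\bigl[s\mapsto b(x+W_s+J_s)\bigr]\,,\quad
 x^+:=x+W_t+H_t\,.
\end{equation}
Only finitely many values of $W$ are needed. We write $\widehat P_t$ for the
kernel of this step. It costs $O(K^4\log^4(1/h))$ evaluations.

\paragraph{One sweep.}
A sweep covers one unit of time on the grid $\tau_k:=\sin^2(\pi k/(2N))$,
$0\le k\le N$, with steps $t_k:=\tau_{k+1}-\tau_k$. The first and last steps are
Euler steps $x^+=x+t_kb(x)+W_{t_k}$. The others, called interior, use
\eqref{eq:step}. We write $\mathsf S$ for the kernel of a sweep. From
$t_k=\sin\frac\pi{2N}\sin\frac{\pi(2k+1)}{2N}$ we get $t_k\le h$,
$t_k\le3t_{k+1}$, and
\begin{equation}\label{eq:grid}
 t_0=t_{N-1}\le h^2\,,\qquad
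 t_k\le Ch\sqrt{\min\{\tau_k,1-\tau_{k+1}\}}\quad(1\le k\le N-2)\,.
\end{equation}

\section{Upper bound at equilibrium}\label{sec:eq}

\begin{theorem}[Equilibrium upper bound]\label{thm:eq-up}
Assume \eqref{eq:sde} and \eqref{eq:contr} with $\beta=1$. Take $K=\kappa$ and
$h\le\min\{1/(24\kappa),(\kappa d)^{-1/4}\}$. For every $M\ge1$,
\[
 (\TV+\Wa)(\delta_{x_0}\mathsf S^M,\pi)
 \le C\kappa\sqrt d\,e^{-M/(4\kappa)}+C\kappa^{3/2}\sqrt d\,h^2\,.
\]
In particular, for $0<\eps\le1$, accuracy $\eps$ is reached with at most
$C\kappa^6d^{1/4}\eps^{-1/2}\log^5(2\kappa d/\eps)$ evaluations.
\end{theorem}

We describe the three ingredients here. They are proved in
Appendices~\ref{app:local} and~\ref{app:quad}.

\paragraph{The local error.}
The exact step is $X_t^x=x+W_t+I_t$, where $I_t:=\int_0^tb(X_s^x)\,\dd s$. Given
$W_t$, both $I_t$ and $H_t$ fluctuate by $O(t^{3/2})$ in each direction. By a
Stein kernel bound, these fluctuations cost $O(t^3\sqrt d)$ per step, which is
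$O(h^2\sqrt d)$ in total. What remains is the conditional mean of the quadrature
error along the exact path:
\begin{equation}\label{eq:rho}
 R_t:=\E\bigl[\widetilde Q_t^U[b(X^x_\cdot)]-I_t\bigm|W_t,U\bigr]\,,\qquad
 \rho_t(x):=\norm{R_t}_{L^2}\,.
\end{equation}
The first ingredient says that $\rho_t$ has to be small only on average under the
exact law. It does not use contractivity.

\begin{proposition}[Accumulation over a sweep]\label{prop:sweep}
Let $b$ be regular and $1$-Lipschitz, and let $p_\tau=p_0P_\tau$. Suppose that
$p_\tau(m)\le\mathsf m$ for all $\tau\in[0,1]$, and that
$\norm{\rho_t}_{L^2(p_{\tau_k})}\le t\,\mathsf r$ for every interior $k$ and every
$t\le t_k$. Then, for every law $\nu$ with a finite first moment,
\[
 (\TV+\Wa)(\nu\mathsf S,p_1)\le C\,\{\Wa(\nu,p_0)+\mathcal E\}\,,\qquad
 \mathcal E:=h^2\mathsf m+h\mathsf r+h\mathsf r^2\,.
\]
\end{proposition}

\paragraph{Cancellation at stationarity.}
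For an individual $x$, the function $\rho_t$ can be of order $t^{3/2}\sqrt d$,
because $s\mapsto P_sb(x)$ can oscillate rapidly. Such oscillation cannot occur
in $L^2(\pi)$. Let $a$ be a regular drift with generator $L_a$ and with an
invariant law $p$ of finite second moment. We say that $(a,p)$ has
\emph{sector constant} $K\ge1$ if
\[
 |\operatorname{Im}\ip{L_af}{f}_{L^2(p)}|\le K\,\norm{\nabla f}^2_{L^2(p)}
 \qquad\text{for all complex-valued }f\in\cC\,.
\]

\begin{proposition}[Dimension-free sector condition]\label{prop:sector}
Let $b$ be regular and satisfy \eqref{eq:sde} and \eqref{eq:contr} with
$\beta=1$. For real $f,g\in\cC$,
\begin{equation}\label{eq:sector}
 \Bigl|\int(g\,Lf+\nabla g\cdot\nabla f)\,\dd\pi\Bigr|
 \le\kappa\int|\nabla f|\,|\nabla g|\,\dd\pi\,.
\end{equation}
Hence $(b,\pi)$ has sector constant $\kappa$.
\end{proposition}

The direct bound on $b\cdot\nabla f$ loses a factor $\sqrt d$. The proof instead
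represents the stationary probability current through the curl of $b$, which is
bounded in operator norm. The last ingredient turns the sector condition into
accuracy of the quadrature, conditionally on both the initial point and the
Brownian increment.

\begin{proposition}[Conditional quadrature error]\label{prop:quad}
Let $(a,p)$ have sector constant $K$, and let $\dd Y=a(Y)\,\dd t+\dd W$ with
$Y_0\sim p$. For every $f\in L^2(p;\R^d)$, $t>0$ and $U\in[0,1]$,
\[
 \Bigl\lVert\E\Bigl[\widetilde Q_t^U[f(Y_\cdot)]-\int_0^tf(Y_s)\,\dd s
   \Bigm|Y_0,W_t\Bigr]\Bigr\rVert_{L^2}\le Cth^2\,\norm f_{L^2(p)}\,.
\]
\end{proposition}

With $a=f=b$, this lets us take $\mathsf r=Ch^2\sqrt{\kappa d}$ in
Proposition~\ref{prop:sweep}. Contraction of the sweep then gives the theorem;
see Appendix~\ref{sec:complete}.

\section{Upper bound at finite time}

\begin{theorem}[Finite-time upper bound]\label{thm:fin-up}
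Assume \eqref{eq:sde} with $\beta=1$, and take $K=1$. Then
\[
 (\TV+\Wa)(\delta_{x_0}\mathsf S,\Law(X_1^{x_0}))\le C\,(h^2\sqrt d+h^3d)\,.
\]
In particular, for $0<\eps\le1$, accuracy $\eps$ is reached with at most
$C\,(d^{1/3}\eps^{-1/3}+d^{1/4}\eps^{-1/2})\log^4(2d/\eps)$ evaluations.
\end{theorem}

The law $p$ of the diffusion at a given time is not invariant for $b$, but it is
invariant for the reversible drift $\nabla\log p$. Over one step the two
diffusions stay close, so part of the cancellation survives. Write
$\mathcal I(p):=\int|\nabla\log p|^2\,\dd p$ for the Fisher information.

\begin{proposition}[Cancellation away from equilibrium]\label{prop:fisher}
Let $b$ be regular and $1$-Lipschitz, and let $p$ have a finite second moment.
For $t\le h$,
\[
 \norm{\rho_t}_{L^2(p)}\le Ct\,\bigl\{t\sqrt{\mathcal I(p)}+h\,\norm m_{L^2(p)}\bigr\}\,.
\]
\end{proposition}

This gives $\mathsf r=Ch\sqrt d$. The remaining error is centered by the random
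shift $U$, and it enters Proposition~\ref{prop:sweep} through
$h\mathsf r^2=Ch^3d$. That term is responsible for the exponent $1/3$.

\section{Lower bounds}\label{sec:lower}

An \emph{$n$-query algorithm} is an adaptive randomized algorithm that evaluates
$b$ at most $n$ times. Its other computation is unrestricted. In both
constructions $x_0=0$. The proofs are in Appendix~\ref{app:lower}.

\subsection{Equilibrium}

\begin{theorem}[Equilibrium lower bound]\label{thm:eq-low}
There are universal $c,\eps_0>0$ and $d_0$ with the following property. Let
$d\ge d_0$ and $0<\eps\le\eps_0$. If an $n$-query algorithm samples within total
variation distance $\eps$ of $\pi$ for every drift satisfying \eqref{eq:sde} and
\eqref{eq:contr} with $\kappa=2$, then
\[
 n\ge c\min\{d^{1/4}\eps^{-1/2},\,d^{1/3}\}\,.
\]
\end{theorem}

We may assume $n\ge1$. Let $k:=\lfloor d/5\rfloor$ and write $x=(u,v)$, with
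$u=(u_1,\dots,u_k)\in(\R^3)^k$ and $v\in\R^{2k}$. Any remaining coordinates get
the linear drift $-x_j$ and play no role. Put
\[
 \delta:=\frac1{10\sqrt n}\,,\qquad\lambda:=\lambda_0\delta\,,
\]
where $\lambda_0\le1$ is a small universal constant, and let
$\gamma\in(0,1/12]$ be an amplitude. Draw independent uniform signs
$\sigma_1,\dots,\sigma_k$. Given them, draw independent signs $\xi_{i,z}$,
$z\in\mathbb Z^3$, with mean $\delta\sigma_i$. Independently, draw a Haar
orthogonal matrix $O$ of size $2k$. With the hat function
$\psi(y):=\prod_{l=1}^3(1-|y_l|)_+$, set
\begin{equation}\label{eq:hard}
 F_i(u):=\gamma\lambda\sum_{z\in\mathbb Z^3}\xi_{i,z}\,\psi(u_i/\lambda-z)\,,\qquad
 b(u,v):=\bigl(-u,\;-v+O\,(F(u),0)\bigr)\,.
\end{equation}
The translates of $\psi$ sum to one, and at most eight are nonzero at any point.
The map $F\colon\R^{3k}\to\R^k$ has Lipschitz constant at most
$2\sqrt3\,\gamma\le1/3$. So $b$ satisfies our assumptions with $\beta=4/3$ and
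$\alpha=2/3$, and $|b(0)|\le\sqrt d$.

The mechanism is as follows. The field $F_i$ has mean
$\gamma\lambda\delta\sigma_i$. A three-dimensional diffusion visits about
$\lambda^{-2}$ cells in unit time, so it averages the oscillations down to
variance $O(\lambda^4)$. An algorithm sees at most $8n$ cells and is left with
variance of order $\lambda^2/n$, which is larger when $\lambda_0$ is small. It
cannot compensate by adding less noise in the affected directions, because $O$
hides all but $n$ of them. An excess variance of order $n^{-2}$ in $k$
directions is visible at level $\sqrt k/n^2$.

\subsection{Finite time}

\begin{theorem}[Finite-time lower bound]\label{thm:fin-low}
There are universal $c>0$ and $d_0$ with the following property. Let $d\ge d_0$
and $n\le cd^{1/3}$. For every $n$-query algorithm there is a $1$-Lipschitz drift
with $b(0)=0$ for which the output is at total variation distance at least $0.9$
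from $\Law(X_1^0)$.
\end{theorem}

Here the drift is $b(u,v)=(0,\varphi(|u|))$ with $u\in\R^{d-1}$ and $v\in\R$. The
radius $|u|$ grows almost deterministically to order $\sqrt d$. Sampling $v$
therefore requires integrating a Lipschitz function over a range of that length.
Proposition~\ref{prop:sector} is what rules out such a clock at equilibrium.

\appendix

\section{The local error and its accumulation}\label{app:local}

Throughout this appendix, $b$ is regular and $1$-Lipschitz. We proceed in three
steps.
\begin{enumerate}
\item \emph{Smoothing.} Lemmas~\ref{lem:stein} and~\ref{lem:semigroup} show that
a centered fluctuation is tested against a Hessian of dimension-free
Hilbert--Schmidt norm.
\item \emph{One step.} Lemma~\ref{lem:local} reduces the local error to $\rho_t$.
\item \emph{One sweep.} Since $\rho_t$ is Lipschitz, we can pass from the
numerical law to the exact law and close with Gr\"onwall's inequality.
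\end{enumerate}

\subsection{Smoothing estimates}

Below, $G$ is a standard Gaussian vector or a Brownian bridge. In the second
case, Lipschitz constants refer to the Cameron--Martin norm.

\begin{lemma}[Centered perturbations]\label{lem:stein}
\begin{enumerate}[label=(\alph*),leftmargin=*]
\item Let $\Xi(G)\in\R^d$ be centered and $\ell$-Lipschitz, and let $u\in C^2$ be
Lipschitz with $\norm{\nabla^2u}_\HS\le G_2$. Then
$|\E u(y+\Xi)-u(y)|\le\frac12G_2\ell^2\sqrt d$ for every $y$.
\item Let $Y$ be Gaussian with covariance $\sigma^2I_d$ and independent of $G$.
Let $F(Y,G)\in\R^d$ be $\ell'$-Lipschitz in $Y$ and $\ell$-Lipschitz in $G$, and
put $\bar F(Y):=\E[F\mid Y]$. For $1$-Lipschitz $\phi$ and $0<\zeta\le\sigma$,
\[
 |\E\phi(Y+F)-\E\phi(Y+\bar F)|\le\sqrt d\,\Bigl(2\ell'\zeta+\frac{\ell^2}{2\zeta}\Bigr)\,.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Conditioning on finitely many Gaussian coordinates preserves the hypotheses
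and approximates $\Xi$ in $L^2$, so we may take $G$ finite-dimensional. Let
$G_q:=qG+\sqrt{1-q^2}\,G'$ with $G'$ an independent copy. The Gaussian covariance
identity \cite{HP95} gives
\[
 \frac{\dd}{\dd s}\,\E u(y+s\Xi)=\E\ip\Xi{\nabla u(y+s\Xi)}
 =s\int_0^1\E\ip{\nabla^2u(y+s\Xi)}{D\Xi(G)\,D\Xi(G_q)^\top}_\HS\,\dd q\,.
\]
The last matrix is $d\times d$ with operator norm at most $\ell^2$, so its
Hilbert--Schmidt norm is at most $\ell^2\sqrt d$. Integrate over $s\in[0,1]$.

(b) Write $Y=Y'+\zeta Z$, where $Y'$ is Gaussian and $Z$ is an independent
standard Gaussian. Replacing the first argument of $F$ and of $\bar F$ by $Y'$
costs at most $\ell'\zeta\sqrt d$ each. Averaging over $Z$ then replaces $\phi$
by $u=\E\phi(\cdot+\zeta Z)$. We have
$\nabla^2u=\zeta^{-1}\E[\nabla\phi(\cdot+\zeta Z)Z^\top]$, so
$\norm{\nabla^2u}_\HS\le1/\zeta$ by Bessel's inequality. Apply (a) given $Y'$.
\end{proof}

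\begin{lemma}[Derivatives of the semigroup]\label{lem:semigroup}
For $f\in\cC$ and $0<s\le1$, pointwise,
\begin{align*}
 |\nabla P_sf|&\le C\,\norm{\nabla f}_\infty\,,&
 \norm{\nabla^2P_sf}_\HS&\le Cs^{-1/2}\,\norm{\nabla f}_\infty\,,\\
 |\nabla P_sf|&\le Cs^{-1/2}\,\norm f_\infty\,,&
 \norm{\nabla^2P_sf}_\HS&\le Cs^{-1}\,\norm f_\infty\,.
\end{align*}
\end{lemma}

\begin{proof}
The Jacobian of the flow has norm at most $e^s$, so
$|\nabla P_sf|^2\le e^{2s}P_s|\nabla f|^2$. Hence
\[
 P_sf^2-(P_sf)^2=2\int_0^sP_r|\nabla P_{s-r}f|^2\,\dd r\ge2se^{-2s}\,|\nabla P_sf|^2\,.
\]
This proves both gradient bounds. Summing over components also gives
$\norm{\nabla P_sg}_\HS\le Cs^{-1/2}\sup|g|$ for vector fields $g$. The field
$v_s:=\nabla P_sf$ solves $\partial_sv=Lv+(Db)^\top v$, and so
\[
 v_s=P_sv_0+\int_0^sP_{s-r}\bigl((Db)^\top v_r\bigr)\,\dd r\,.
\]
Differentiating gives the first Hessian bound. The second follows by writing
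$P_s=P_{s/2}P_{s/2}$.
\end{proof}

\subsection{One step}

Define
\[
 a_t(x):=h^2m(x)+\E_U\sum_jw_j\,\rho_{t\theta_j}(x)\,.
\]

\begin{lemma}[Local error]\label{lem:local}
Let $0<t\le h$. Then $\rho_t$ is $Ct$-Lipschitz and $a_t$ is $C$-Lipschitz. If
$|\nabla u|\le G_1$ and $\norm{\nabla^2u}_\HS\le G_2$, then
\begin{equation}\label{eq:loc1}
 |\widehat P_tu-P_tu|\le CG_1ta_t+CG_2t^3\sqrt d+\min\{2G_1\rho_t,\,G_2\rho_t^2\}\,.
\end{equation}
If $u$ is only $1$-Lipschitz, then
\begin{equation}\label{eq:loc2}
 |\widehat P_tu-P_tu|\le Cta_t+Ch^2\sqrt d+\rho_t\,.
\end{equation}
An Euler step of length $t$ from $x$ is within $Ct^{3/2}m(x)$ of $\Law(X^x_t)$ in
$\Wa$, and within $Ctm(x)$ in $\TV$.
\end{lemma}

\begin{proof}
\emph{Lipschitz bounds.}
Fix the shifts. If $x$ and the path $W$ move by at most $\varrho$ in uniform
norm, then each of $I_s$, $J_s$, $H_s$ and $\widetilde Q_s^U[b(X^x)]$ moves by at
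most $Cs\varrho$. This proves the claims about $\rho_t$ and $a_t$. Now split $W$
on $[0,s]$ into the linear interpolation of $W_s$ and an independent bridge. Then
$I_s,J_s,H_s$ are $Cs$-Lipschitz in $W_s$ and $Cs^{3/2}$-Lipschitz in the bridge.
Write $\bar I_s,\bar J_s,\bar H_s$ for their averages over this bridge.

\emph{The inner rule.}
Passing from $\widetilde Q_s$ to $Q_s$ moves nodes of total weight at most $Csh$
by at most $sh$. So \eqref{eq:disp} gives, for $s\le h$ and every shift,
\begin{equation}\label{eq:clamp}
 \E\bigl|Q_s[b(X^x)]-\widetilde Q_s[b(X^x)]\bigr|\le Csh^2m(x)\,.
\end{equation}
Also $X_r^x-(x+W_r)=I_r$, so $\E|J_s-Q_s^{U'}[b(X^x)]|\le Cs^2m(x)$. Averaging
over $U'$ and using \eqref{eq:rho},
\begin{equation}\label{eq:inner}
 \E|\bar J_s-\bar I_s|\le Ch^2m(x)+\rho_s(x)\,.
\end{equation}

\emph{The outer rule.}
Let $s=t\theta_j$, and condition on $W_t,U,U'$. Then $W_s$ is Gaussian with
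variance $2t\theta_j(1-\theta_j)\ge th$ per coordinate, and it is independent of
the bridge on $[0,s]$. Apply Lemma~\ref{lem:stein}(b) with $Y=x+W_s$,
$\zeta=\sqrt{th}$ and $\phi=\ip eb$ for a unit vector $e$, once with $F=I_s$ and
once with $F=J_s$. Since $s\zeta+s^3/\zeta\le2h^2$, taking the supremum over $e$
gives
\[
 \bigl|\E[b(x+W_s+J_s)-b(X_s^x)\mid W_t,U,U']\bigr|
 \le Ch^2\sqrt d+\E\bigl[|\bar J_s-\bar I_s|\bigm|W_t,U,U'\bigr]\,.
\]
Multiply by $tw_j$, sum over $j$, and use \eqref{eq:clamp} and \eqref{eq:inner}.
Because $\bar I_t+R_t=\E[\widetilde Q_t^U[b(X^x)]\mid W_t,U]$, we obtain
\begin{equation}\label{eq:mean}
 \E|\bar H_t-\bar I_t-R_t|\le Cta_t(x)\,.
\end{equation}

\emph{Conclusion.}
We compare $\E u(x+W_t+H_t)$ with $\E u(x+W_t+I_t)$. By
Lemma~\ref{lem:stein}(a), applied given $W_t,U,U'$, replacing $H_t$ and $I_t$ by
$\bar H_t$ and $\bar I_t$ costs $CG_2t^3\sqrt d$. By \eqref{eq:mean}, replacing
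$\bar H_t$ by $\bar I_t+R_t$ costs $CG_1ta_t$. Put $y:=x+W_t+\bar I_t$. By
\eqref{eq:rule} we have $\E[R_t\mid W_t]=0$, and therefore
\[
 |\E[u(y+R_t)-u(y)]|=|\E[u(y+R_t)-u(y)-\nabla u(y)\cdot R_t]|
 \le\min\{2G_1\rho_t,G_2\rho_t^2\}\,.
\]
This proves \eqref{eq:loc1}. For \eqref{eq:loc2}, make the first replacement with
Lemma~\ref{lem:stein}(b) and $\zeta=\sqrt{th}$, and bound the last term by
$\E|R_t|\le\rho_t$.

For the Euler step, the $\Wa$ bound follows from synchronous coupling and
\eqref{eq:disp}. By Girsanov's theorem, its relative entropy with respect to the
exact step is at most
$\frac14\int_0^t\E|b(x+sb(x)+W_s)-b(x)|^2\,\dd s\le Ct^2m(x)^2$. Pinsker's
inequality gives the $\TV$ bound.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:sweep}}

Let $\nu_j$ be the law after $j$ steps, let $\mathsf K_j$ be the kernel of step
$j$, and put $e_j:=\Wa(\nu_j,p_{\tau_j})$. For $f\in\cC$,
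\begin{equation}\label{eq:tele}
 (\nu_k-p_{\tau_k})(f)=(\nu-p_0)(P_{\tau_k}f)
 +\sum_{j<k}\nu_j\bigl((\mathsf K_j-P_{t_j})\,P_{\tau_k-\tau_{j+1}}f\bigr)\,.
\end{equation}

\emph{Passing to the exact law.}
Let $j$ be interior. The right side of \eqref{eq:loc1} with $t=t_j$ is
$CG_1t_j$-Lipschitz in $x$, because $z\mapsto\min\{2G_1z,G_2z^2\}$ has slope at
most $4G_1$. So we may integrate it against $p_{\tau_j}$ instead of $\nu_j$, at a
cost of $CG_1t_je_j$. By hypothesis, $p_{\tau_j}(a_{t_j})\le C\mathcal E$ and
$p_{\tau_j}(\rho_{t_j}^2)\le t_j^2\mathsf r^2$. By \eqref{eq:grid} and
$\mathsf m\ge\sqrt d$, we have
$t_j^2\sqrt d+t_j\mathsf r^2\le C\sqrt{1-\tau_{j+1}}\,\mathcal E$. Hence
\begin{equation}\label{eq:term}
 |\nu_j((\mathsf K_j-P_{t_j})u)|
 \le Ct_j\,\bigl\{G_1(e_j+\mathcal E)+G_2\sqrt{1-\tau_{j+1}}\,\mathcal E\bigr\}\,.
\end{equation}
In the same way, \eqref{eq:loc2} and the Euler bound give, for every $j$ and
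every $1$-Lipschitz $u$,
\begin{equation}\label{eq:term2}
 |\nu_j((\mathsf K_j-P_{t_j})u)|\le C\,(\mathcal E+t_je_j)\,.
\end{equation}

\emph{Wasserstein distance.}
Let $f$ be $1$-Lipschitz. In \eqref{eq:tele}, use \eqref{eq:term2} for $j=0$ and
$j=k-1$. For the other terms use \eqref{eq:term}, where
Lemma~\ref{lem:semigroup} gives $G_1\le C$ and
$G_2\le C(\tau_k-\tau_{j+1})^{-1/2}$. Since $t_j\le3t_{j+1}$, comparison with an
integral gives $\sum_{j<k-1}t_j(\tau_k-\tau_{j+1})^{-1/2}\le C$. Thus
\[
 e_k\le C\,(e_0+\mathcal E)+C\sum_{j<k}t_je_j\,,
\]
and Gr\"onwall's inequality yields $\max_ke_k\le C(e_0+\mathcal E)$.

\emph{Total variation.}
Let $|f|\le1$ and $k=N$. By Lemma~\ref{lem:semigroup}, the first term of
\eqref{eq:tele} and the term $j=0$ are at most $C(e_0+\mathcal E)$. For interior
$j$ we have $G_1\le C(1-\tau_{j+1})^{-1/2}$ and $G_2\le C(1-\tau_{j+1})^{-1}$. So
\eqref{eq:term} is at most $Ct_j(1-\tau_{j+1})^{-1/2}(e_0+\mathcal E)$, and these
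terms sum to $C(e_0+\mathcal E)$. The last step is an Euler step of length at
most $h^2$, and it contributes at most $Ch^2(\mathsf m+e_{N-1})$. \qed

\section{Proofs of the upper bounds}\label{app:quad}

We prove the sector condition, deduce the accuracy of the quadrature, transfer it
to non-stationary laws, and then assemble the two theorems.

\subsection{Proof of Proposition~\ref{prop:sector}}

Put $\mathcal D_i:=\partial_i+b_i$. For a smooth vector field $\omega$, let
\[
 \Lambda(\omega):=\int\sum_i\mathcal D_i\omega_i\,\dd\pi\,.
\]
Under \eqref{eq:contr}, $\pi$ has moments of all orders. So invariance gives
$\Lambda(\nabla\phi)=\int L\phi\,\dd\pi=0$ for every smooth $\phi$ whose
derivatives grow polynomially. The left side of \eqref{eq:sector} is
$|\Lambda(\omega^0)|$, where $\omega^0:=g\nabla f$.

Let $A_t:=D_xX_t^x$, and pull $\omega^0$ back along the flow:
$\omega^t(x):=\E[A_t^\top\omega^0(X_t^x)]$. By the Feynman--Kac formula,
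$\partial_t\omega^t=L\omega^t+(Db)^\top\omega^t$. In terms of the curl
$\Omega^t_{ij}:=\partial_i\omega^t_j-\partial_j\omega^t_i$, this reads
\[
 \partial_t\omega^t_j=\partial_j\Bigl(\sum_i\mathcal D_i\omega_i^t\Bigr)
 +\sum_i\mathcal D_i\Omega^t_{ij}\,.
\]
The first term is a gradient, so $\Lambda$ annihilates it. Since $\Omega^t$ is
antisymmetric and $[\mathcal D_j,\mathcal D_i]=\partial_jb_i-\partial_ib_j$,
\begin{equation}\label{eq:curl}
 \frac{\dd}{\dd t}\Lambda(\omega^t)
 =\int\sum_{i,j}\mathcal D_j\mathcal D_i\Omega^t_{ij}\,\dd\pi
 =\int\sum_{i,j}(\partial_jb_i)\,\Omega^t_{ij}\,\dd\pi\,.
\end{equation}
The curl commutes with pullback, so
\[
 \Omega^t(x)=\E\bigl[A_t^\top(\nabla g\,\nabla f^\top-\nabla f\,\nabla g^\top)(X_t^x)\,A_t\bigr]\,.
\]
Contractivity gives $\norm{A_t}_{\mathrm{op}}\le e^{-t/\kappa}$. Hence the nuclear
norm of $\Omega^t$ is at most $2e^{-2t/\kappa}P_t(|\nabla f||\nabla g|)$. As
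$\norm{Db}_{\mathrm{op}}\le1$, the absolute value of \eqref{eq:curl} is at most
$2e^{-2t/\kappa}\int|\nabla f||\nabla g|\,\dd\pi$.

The second variation equation shows that $D_xA_t$ also decays like
$e^{-t/\kappa}$, with a constant depending on $b$. So $\omega^t$ and its
derivative tend to zero uniformly, and $\Lambda(\omega^t)\to0$. Integrating
\eqref{eq:curl} over $t\ge0$ proves \eqref{eq:sector}. Finally, for
$f=f_1+\mathrm if_2$,
\[
 |\operatorname{Im}\ip{Lf}f|=|\Lambda(f_1\nabla f_2)-\Lambda(f_2\nabla f_1)|
 \le2\kappa\,\norm{\nabla f_1}\,\norm{\nabla f_2}\le\kappa\,\norm{\nabla f}^2\,.
 \tag*{\qed}
\]

\subsection{Proof of Proposition~\ref{prop:quad}}

In this subsection $P_t$ is the semigroup of $Y$ and $\norm\cdot$ is the
$L^2(p)$ norm. Tensor-valued functions carry the Hilbert--Schmidt norm, so scalar
operator bounds extend to them by summing over components.

\emph{The semigroup at complex times.}
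The space $\cC$ is dense and invariant, so it is a core for $L_a$. Invariance of
$p$ gives $\operatorname{Re}\ip{-L_af}f=\norm{\nabla f}^2$. We use a standard fact
\cite[Theorem~IX.1.24]{Kat95}. If the generator $L_a$ of a contraction semigroup
on a Hilbert space satisfies
$|\operatorname{Im}\ip{L_af}f|\le K\operatorname{Re}\ip{-L_af}f$, then $P_z$ is
holomorphic and contractive on $|\arg z|<\arctan(1/K)$. Let
$\Sigma:=\{z\ne0:|\arg z|\le1/(2K)\}$. For $z\in\Sigma$, the disc of radius
$|z|/(4K)$ about $z$ lies in that sector. Cauchy's estimate then gives
\begin{equation}\label{eq:gradz}
 \norm{\nabla P_zf}^2\le\norm{L_aP_zf}\,\norm{P_zf}\le\frac{4K}{|z|}\,\norm f^2\,,
 \qquad z\in\Sigma\,.
\end{equation}

\emph{Conditioning on a Brownian increment.}
For $f\in\cC$, It\^o's formula gives
\[
 f(Y_s)=P_sf(Y_0)+\sqrt2\int_0^s\nabla P_{s-r}f(Y_r)\cdot\dd B_r\,.
\]
We iterate this, as in \cite{VK76}. Given $Y_0$, each remainder is orthogonal to
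the lower Wiener chaoses. So the $k$-th chaos of $f(Y_s)$ is the iterated
integral, over $0<r_1<\dots<r_k<s$, of the kernel
$2^{k/2}\,P_{r_1}\nabla P_{r_2-r_1}\cdots\nabla P_{s-r_k}f(Y_0)$. For $T\ge s$ it
follows that
\begin{equation}\label{eq:chaos}
 \E[f(Y_s)\mid Y_0,B_T]
 =\sum_{k\ge0}\Bigl(\frac2T\Bigr)^{k/2}
 \bigl\langle\mathcal T_k(s)(Y_0),\mathrm{He}_k(B_T/\sqrt T)\bigr\rangle\,.
\end{equation}
Here $\mathrm{He}_k$ is the $k$-th Hermite tensor and
\[
 \mathcal T_k(z):=z^k\int_{q_i>0,\ q_0+\dots+q_k=1}
 P_{zq_0}\nabla P_{zq_1}\cdots\nabla P_{zq_k}f\;\dd q_1\cdots\dd q_k\,.
\]
To check \eqref{eq:chaos}, test both sides against $\exp(v\cdot B_T-T|v|^2/2)$
for $v\in\R^d$. Each gives $\sum_k2^{k/2}\ip{\mathcal T_k(s)}{v^{\otimes k}}$.

Each $\mathcal T_k$ is holomorphic in the interior of $\Sigma$. By
\eqref{eq:gradz} and the Dirichlet integral,
\[
 \norm{\mathcal T_k(z)}\le\frac{(4\pi K|z|)^{k/2}}{\Gamma(k/2+1)}\,\norm f\,.
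\]
For a fixed tensor $\mathcal T$ and standard Gaussian $G$, we have
$\E|\ip{\mathcal T}{\mathrm{He}_k(G)}|^2\le k!\,\norm{\mathcal T}_\HS^2$. Also
$k!\le2^k\Gamma(k/2+1)^2$. So the $k$-th term of \eqref{eq:chaos}, at $z$ in
place of $s$, has $L^2$ norm at most $(16\pi K|z|/T)^{k/2}\norm f$. Therefore
\eqref{eq:chaos} extends holomorphically to the interior of
$\Sigma\cap\{|z|\le T/(64\pi K)\}$, with $L^2$ norm at most $2\norm f$. By density
this holds for every $f\in L^2(p;\R^d)$.

\emph{Analyticity inside a step.}
Let $g(r):=\E[f(Y_r)\mid Y_0,W_t]$ for $0<r<t$. Fix $r_0\in(0,t)$, and put
\[
 \ell:=\frac{\min\{r_0,t-r_0\}}{128\pi K}\,,\qquad r_1:=r_0-\ell\,,\qquad T:=t-r_1\,.
\]
By the Markov property, for $r_1<r<t$,
\[
 g(r)=\E\bigl[\E[f(Y_r)\mid Y_{r_1},B_t-B_{r_1}]\bigm|Y_0,W_t\bigr]\,.
\]
Since $Y_{r_1}\sim p$, the inner expectation is \eqref{eq:chaos} at $s=r-r_1$.
The outer one is a contraction of $L^2$ that does not depend on $r$. The disc
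$|z-\ell|<\ell/(4K)$ lies in the region found above. Hence $g$ extends
holomorphically, with norm at most $2\norm f$, to the disc of radius
$c\min\{r_0,t-r_0\}/K^2$ about $r_0$. These extensions agree on overlaps.

\emph{The trapezoidal rule.}
For real $u$ and $|y|\le1$ we have
$|\vartheta'(u+\mathrm iy)|\le C\vartheta'(u)\le C\min\{\vartheta(u),1-\vartheta(u)\}$.
So $\Phi(u):=\vartheta'(u)\,g(t\vartheta(u))$ is holomorphic on a strip
$|\operatorname{Im}u|\le y_0:=c/K^2$, where
$\norm{\Phi(u+\mathrm iy)}_{L^2}\le C\vartheta'(u)\norm f$. Shifting the contour
bounds the Fourier transform of $\Phi$ at frequency $\xi$ by
$Ce^{-y_0|\xi|}\norm f$. Poisson summation, as in \cite{TW14}, gives
\[
 \Bigl\lVert\widetilde Q_t^U[g]-\int_0^tg\Bigr\rVert_{L^2}
 =t\,\Bigl\lVert\eta\sum_i\Phi(\eta(i+U))-\int_\R\Phi\Bigr\rVert_{L^2}
 \le Ct\,\norm f\sum_{j\ge1}e^{-2\pi jy_0/\eta}\,.
\]
For $c_0$ small, the last sum is at most $2h^2$. \qed

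\subsection{Proof of Proposition~\ref{prop:fisher}}

We may assume $\mathcal I(p)<\infty$. Multiply $p$ by the square of a wide smooth
cutoff, normalize, and convolve with a narrow Gaussian. The resulting laws
converge to $p$ in the $2$-Wasserstein distance, and the limit superior of their
Fisher informations is at most $\mathcal I(p)$. Their scores are regular, because
derivatives of the score are, up to constants, cumulants of compactly supported
laws. Since $\rho_t$ and $m$ are Lipschitz, it suffices to treat the case where
$a:=\nabla\log p$ is regular.

The generator $L_a$ is symmetric in $L^2(p)$, so $(a,p)$ has sector constant $1$.
Run $X$ with drift $b$ and $Y$ with drift $a$, from the same $X_0=Y_0\sim p$ and
with the same noise. For $s\le t$, stationarity of $Y$ and \eqref{eq:disp} give
\[
 \norm{X_s-Y_s}_{L^2}\le\int_0^s\bigl(\norm{b(X_r)}_{L^2}+\norm{a(Y_r)}_{L^2}\bigr)\,\dd r
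 \le Ct\,\bigl(\norm m_{L^2(p)}+\sqrt{\mathcal I(p)}\bigr)\,.
\]
Replacing $X$ by $Y$ in \eqref{eq:rho} changes the $L^2$ norm by at most $3t$
times this bound. After the replacement, Proposition~\ref{prop:quad} with $f=b$
bounds the norm by $Cth^2\norm m_{L^2(p)}$. \qed

\subsection{Completion of the upper bounds}\label{sec:complete}

\begin{proof}[Proof of Theorem~\ref{thm:eq-up}]
Let $x_\star$ be the zero of $b$. Integrating $L|x-x_\star|^2$ against $\pi$ gives
$\int|x-x_\star|^2\,\dd\pi\le\kappa d$. Hence
$\norm m_{L^2(\pi)}\le2\sqrt{\kappa d}$. Since
$|x_0-x_\star|\le\kappa|b(x_0)|$, we also have
$\Wa(\delta_{x_0},\pi)\le C\kappa\sqrt d$. By Propositions~\ref{prop:sector}
and~\ref{prop:quad}, we may apply Proposition~\ref{prop:sweep} with $p_0=\pi$ and
$\mathsf r=Ch^2\sqrt{\kappa d}\le C$. For every $\nu$, this gives
\begin{equation}\label{eq:onesweep}
 (\TV+\Wa)(\nu\mathsf S,\pi)\le C\,\bigl\{\Wa(\nu,\pi)+h^2\sqrt{\kappa d}\bigr\}\,.
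\end{equation}

Next, fix the randomness in \eqref{eq:step}. The Jacobian of $x\mapsto x^+$ is
$I+tA+A'$, where $A=\sum_jw_jDb(y_j)$ for some points $y_j$, and
$\norm{A'}_{\mathrm{op}}\le4t^2$. By \eqref{eq:rule},
$\norm A_{\mathrm{op}}\le2$ and $A+A^\top\preceq-I/\kappa$. So the Jacobian has
norm at most $1-t/(2\kappa)+6t^2\le1-t/(4\kappa)$. The same bound holds for the
Euler steps. Thus $\mathsf S$ contracts $\Wa$ by the factor $e^{-1/(4\kappa)}$.
Together with \eqref{eq:onesweep} for $\nu=\pi$, this yields
\[
 \Wa(\delta_{x_0}\mathsf S^{M-1},\pi)
 \le C\kappa\sqrt d\,e^{-M/(4\kappa)}+C\kappa h^2\sqrt{\kappa d}\,.
\]
One more use of \eqref{eq:onesweep} proves the error bound. Finally, take
$N=\lceil C\kappa d^{1/4}\eps^{-1/2}\rceil$ and
$M=\lceil C\kappa\log(2\kappa d/\eps)\rceil$. Each of the $MN$ steps costs
$O(\kappa^4\log^4N)$ evaluations.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fin-up}]
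Let $p_\tau:=\Law(X_\tau^{x_0})$. By \eqref{eq:disp},
$\norm m_{L^2(p_\tau)}\le C\sqrt d$. We bound the Fisher information by the
integration by parts of \cite{Wan14}. Fix $v\in\R^d$, and perturb $B$ in the
adapted direction with derivative $(I-s\,Db(X_s))v/(\sqrt2\,\tau)$. The first
variation of $X_s$ is then $sv/\tau$. Hence, for $f\in\cC$,
\[
 \E\nabla f(X_\tau)=\E[f(X_\tau)\,\Psi]\,,\qquad
 \Psi:=\frac1{\sqrt2\,\tau}\int_0^\tau(I-s\,Db(X_s))^\top\dd B_s\,.
\]
So $\nabla\log p_\tau(X_\tau)=-\E[\Psi\mid X_\tau]$, and
$\mathcal I(p_\tau)\le\E|\Psi|^2\le2d/\tau$.

For interior $k$ and $t\le t_k\le Ch\sqrt{\tau_k}$,
Proposition~\ref{prop:fisher} now gives
$\norm{\rho_t}_{L^2(p_{\tau_k})}\le Cth\sqrt d$. Apply
Proposition~\ref{prop:sweep} with $\nu=p_0$, $\mathsf m=C\sqrt d$ and
$\mathsf r=Ch\sqrt d$. For the query bound, take
$N=\lceil C(d^{1/3}\eps^{-1/3}+d^{1/4}\eps^{-1/2})\rceil$.
\end{proof}

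\section{Proofs of the lower bounds}\label{app:lower}

\subsection{Proof of Theorem~\ref{thm:eq-low}}

We may assume that $k$ is large and that $n\le c_1\sqrt k$ for a small constant
$c_1\le1$, since otherwise there is nothing to prove. Use the random drift
\eqref{eq:hard}, and put
\[
 \mu:=\gamma\lambda\delta\,\sigma\in\R^k\,,\qquad
 D_0:=|\mu|^2=\frac{\gamma^2\lambda_0^2\,k}{10^4n^2}\,.
\]
Take the largest $\gamma\le1/12$ for which $D_0\le\sqrt k$. For $v\in\R^{2k}$,
write $O^\top v-(\mu,0)=(y',y'')\in\R^k\times\R^k$. Our test is the event
\[
 \mathcal A:=\{|y'|>|y''|\}\,.
\]
Let $\P$ be the joint law of the instance and of the $v$-component of an exact
sample. Let $\widehat\P$ be the same for the output of the algorithm. By
assumption, $\TV(\P,\widehat\P)\le\eps$. We bound $\P(\mathcal A)$ from above and
$\widehat\P(\mathcal A)$ from below.

\emph{Step 1: the exact sample.}
At stationarity, the $u$-component is an Ornstein--Uhlenbeck process $Z$, and
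\[
 O^\top v=\Bigl(\int_0^\infty e^{-t}F(Z_{-t})\,\dd t,\;0\Bigr)+(G',G'')\,,
\]
where $(G',G'')$ is a standard Gaussian independent of $Z$ and of the instance.
So $y'=\Xi+G'$ and $y''=G''$, with
\[
 \Xi_i:=\gamma\lambda\sum_z(\xi_{i,z}-\delta\sigma_i)
 \int_0^\infty e^{-t}\,\psi(Z_{i,-t}/\lambda-z)\,\dd t\,.
\]
Given $\sigma$ and $Z$, the terms are independent and centered. Moreover,
$\sum_z\psi(y-z)\psi(\tilde y-z)\le\mathbf 1\{|y-\tilde y|_\infty\le2\}$. The
increment $Z_{i,-t}-Z_{i,-s}$ is a three-dimensional Gaussian with variance
$2(1-e^{-|t-s|})$ per coordinate. Hence
\[
 \E\Xi_i^2\le\gamma^2\lambda^2\int_0^\infty\!\!\int_0^\infty e^{-t-s}
 \min\Bigl\{1,\frac{C\lambda^3}{(|t-s|\wedge1)^{3/2}}\Bigr\}\,\dd t\,\dd s
 \le C\gamma^2\lambda^4\,,
\]
and so $\E|\Xi|^2\le C\lambda_0^2D_0$. The variable $|G''|^2\sim\chi_k^2$ has
density at most $C/\sqrt k$, and
$|y'|^2-|G'|^2=|\Xi|^2+2\ip\Xi{G'}$. Therefore
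\begin{equation}\label{eq:true}
 \P(\mathcal A)\le\frac12+\frac{C\,(\lambda_0^2D_0+\sqrt{D_0})}{\sqrt k}\,.
\end{equation}

\emph{Step 2: the hidden rotation.}
Fix the random seed of the algorithm. A query at $(u,v)$ is equivalent to
observing $O(F(u),0)$. Let $E\subseteq\R^k$ be the span of the vectors $F(u)$ at
the queried points, and let $n'\le n$ be its dimension. Let $\mathcal G$ be
generated by the seed, the signs $\sigma$ and $\xi$, and the answers. Each vector
$F(u)$ is determined by the seed, the signs and the earlier answers. By induction
on the queries, $O$ is therefore conditionally Haar given $\mathcal G$, subject
to its values on $E\times\{0\}$. The output $\widehat v$ is
$\mathcal G$-measurable, so
\[
 O^\top\widehat v=(\widehat\mu,0)+\varrho\,(\Theta',\Theta'')\,.
\]
Here $\widehat\mu\in E$ and $\varrho\ge0$ are $\mathcal G$-measurable, and
$(\Theta',\Theta'')$ is conditionally uniform on the unit sphere of
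$E^\perp\times\R^k$, where $E^\perp$ is the complement of $E$ in $\R^k$.

\emph{Step 3: the signal cannot be estimated.}
Put $D:=|\widehat\mu-\mu|^2$. For each $i$, generate the signs $\xi_{i,z}$ from an
independent sequence of coins with mean $\delta\sigma_i$, using the next coin
whenever a query touches a new site. This does not change any joint law. At most
$8n$ coins of sequence $i$ are used. So $\widehat\mu_i$ is a function of those
$8n$ coins and of variables independent of $\sigma_i$ and of that sequence.

The relative entropy between coins with means $\delta$ and $-\delta$ is at most
$3\delta^2$. By Pinsker's inequality, the two laws of the $8n$ coins are within
$\sqrt{12n\delta^2}<1/2$ in total variation. Hence
$\widehat\P(\widehat\mu_i\sigma_i\le0)\ge1/4$. Every such coordinate contributes
at least $D_0/k$ to $D$, and so
\begin{equation}\label{eq:mmse}
 \widehat\E\min\{D,D_0\}\ge D_0/4\,.
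\end{equation}

\emph{Step 4: the output of the algorithm.}
With $\Upsilon:=|\Theta'|^2-|\Theta''|^2$, we have
\[
 |y'|^2-|y''|^2=D-2\varrho\ip\mu{\Theta'}+\varrho^2\Upsilon\,.
\]
Given $\mathcal G$, the variable $\Upsilon$ has density proportional to
$(1-y^2)^{k/2-1}(1+y)^{-n'/2}$ on $(-1,1)$. Since $n'\le\sqrt k$, this function
is at most $Ce^{-cky^2}$, and it is at least $c$ when $|y|\le k^{-1/2}$. So the
density is at most $C\sqrt k$ everywhere, and at least $c\sqrt k$ on that
interval. For independent chi-square variables,
\[
 \widehat\P(\Upsilon>0\mid\mathcal G)=\P(\chi^2_{k-n'}>\chi_k^2)\ge\frac12-\frac{Cn}{\sqrt k}\,.
\]
Finally, $|\ip\mu{\Theta'}|\le\zeta:=|\ip\mu{\Theta'/|\Theta'|}|$. The variable
$\zeta$ is conditionally independent of $\Upsilon$, and its conditional mean is
at most $C\sqrt{D_0/k}$.

The event $\mathcal A$ contains
$\{\Upsilon>-\min\{D,D_0\}/\varrho^2+2\zeta/\varrho\}$. If $k\le\varrho^2\le4k$,
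then $\min\{D,D_0\}/\varrho^2\le k^{-1/2}$, and the density bounds give
\begin{equation}\label{eq:cond}
 \widehat\P(\mathcal A\mid\mathcal G)
 \ge\frac12+\frac{c\min\{D,D_0\}-C\,(n+\sqrt{D_0})}{\sqrt k}\,.
\end{equation}
It remains to control $\varrho$. We have $|y''|^2=\varrho^2|\Theta''|^2$. By
Chebyshev's inequality, $|\Theta''|^2\in[0.4,0.6]$ except with probability $C/k$.
Under $\P$, we have $|y''|^2\in[0.7k,1.3k]$ except with probability $C/k$. Hence
$\widehat\P(\varrho^2\notin[k,4k])\le\eps+C/k$. Taking $c\le1/2$, the right side
of \eqref{eq:cond} is at most one. Averaging and using \eqref{eq:mmse},
\begin{equation}\label{eq:alg}
 \widehat\P(\mathcal A)\ge\frac12+\frac{cD_0-C\,(n+\sqrt{D_0})}{\sqrt k}-\eps-\frac Ck\,.
\end{equation}

\emph{Step 5: conclusion.}
The constants in \eqref{eq:true} and \eqref{eq:alg} do not depend on $\lambda_0$.
Fix $\lambda_0$ so small that $C\lambda_0^2\le c/2$. Since
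$\widehat\P(\mathcal A)\le\P(\mathcal A)+\eps$ and $n\ge1$, we get
$D_0\le C_*(n+\eps\sqrt k)$ for a universal $C_*$. Take $c_1$ and $\eps_0$ at
most $1/(4C_*)$. Then $D_0<\sqrt k$, which forces $\gamma=1/12$. Therefore
\[
 \frac k{n^2}\le C\,(n+\eps\sqrt k)\,,
\]
and so $n\ge c\min\{k^{1/3},k^{1/4}\eps^{-1/2}\}$. \qed

\begin{remark}
The zero of the drift \eqref{eq:hard} is $(0,O(F(0),0))$, and one query finds it.
So the bound also holds when the zero is given to the algorithm, as the minimizer
is in \cite{Ope26}.
\end{remark}

\subsection{Proof of Theorem~\ref{thm:fin-low}}

Let $k:=d-1$ and $M:=\lfloor c_2k^{1/3}\rfloor$, for a small constant $c_2$.
Divide $[\sqrt k/2,\sqrt k]$ into $M$ intervals of length $\ell=\sqrt k/(2M)$, and
draw independent uniform signs $\sigma_1,\dots,\sigma_M$. On the $j$-th interval,
let $\varphi$ be $\sigma_j$ times the distance to the endpoints, and let
$\varphi=0$ elsewhere. The drift $b(u,v)=(0,\varphi(|u|))$ is $1$-Lipschitz and
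vanishes at the origin.

Write $W=(W',W'')\in\R^k\times\R$. The last coordinate at time one is
$V=\int_0^1\varphi(|W_t'|)\,\dd t+W_1''$. For a standard Gaussian $G\in\R^k$,
$\E(|G|-\sqrt k)^2\le\E(|G|^2-k)^2/k=2$. Hence $\E|V-S|\le4$, where
\[
 S:=\int_0^1\varphi(\sqrt{2kt})\,\dd t=\frac1k\int\varphi(r)\,r\,\dd r
 =\sum_j\sigma_js_j\,,\qquad s_j\ge s_{\min}:=\frac{\sqrt k}{32M^2}\,.
\]
So $\P(|V-S|\le80)\ge0.95$ for every choice of signs.

Each query reveals at most one sign. If $n\le M/2$, then at least $M/2$ signs
remain independent and uniform given the seed and the answers. Erd\H os's
inequality \cite{Erd45} states that a sum of $q$ independent uniform signs, with
coefficients at least $s_{\min}$, lies in a given interval of length $s_{\min}$
with probability at most $2^{-q}\binom q{\lfloor q/2\rfloor}\le q^{-1/2}$. The last
coordinate $\widehat V$ of the output therefore satisfies
\[
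 \P(|\widehat V-S|\le80)\le\sqrt{\frac2M}\,\Bigl(1+\frac{160}{s_{\min}}\Bigr)
 \le\sqrt{\frac2M}+Cc_2^{3/2}\le0.05
\]
for $c_2$ small and $d$ large. This probability is an average over the signs. So
for some choice of signs, the total variation error is at least $0.9$. \qed

\end{document}
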